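\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\eref}[1]{(\ref{e.#1})}
\newcommand{\tref}[1]{Theorem \ref{t.#1}}
\newcommand{\lref}[1]{Lemma \ref{l.#1}}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cost}[1]{\langle #1 \rangle}
\newcommand{\mat}[1]{\begin{pmatrix} #1 \end{pmatrix}}

\begin{document}

\title{The localization length of Gaussian block band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the localization length of the real Gaussian block band matrix. For blocks of size $M$, it is asymptotic to $(12-\lambda^2)M/9$ blocks at every bulk energy $\lambda$. The proof also gives the decay rate of each fractional moment of the resolvent, uniformly in the number of blocks, and the limiting shape of the eigenvectors.
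\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and earlier work}

The numerical work of Casati, Molinari, and Izrailev \cite{CMI} and the nonrigorous sigma model of Fyodorov and Mirlin \cite{FM} predict that the bulk eigenvectors of a random matrix of band width $W$ decay exponentially on the scale $W^2$. The sigma model also predicts the constant in front of $W^2$, which is an explicit multiple of the squared density of states.

For $n \times n$ matrices, localization was proved for $W \ll n^{1/8}$ by Schenker \cite{Schenker}, for $W \ll n^{1/7}$ by Peled, Schenker, Shamis, and Sodin \cite{PSSS}, and for $W \ll n^{1/4}$ by Chen and Smart \cite{CS} and by Cipolloni, Peled, Schenker, and Shapiro \cite{CPSS}. See also the preprint of Goldstein \cite{Goldstein}. Drogin \cite{Drogin} then showed that the localization length is at most $CW^2$, for an unspecified constant $C$ and a large class of block band matrices. Delocalization for $W \geq n^{1/2+\ep}$ is due to Yau and Yin \cite{YY} and Erd\H{o}s and Riabov \cite{ER}.

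More recently, Fan and Zou \cite{FZ} proved Poisson statistics in the localized regime, and Ghosal and Remy \cite{GR} constructed the joint limit of the eigenvalues and eigenvector profiles of a complex block model in the window $n \asymp W^2$. For the block Anderson model, Drogin \cite{Drogin2} bounded the gaps between Lyapunov exponents below by $c/W$, and Yin \cite{Yin} found the localization length up to factors $W^\ep$. Exact formulas are available for some solvable models, such as a chiral band matrix at zero energy \cite{Shapiro} and a continuum multichannel operator \cite{Grabsch}.

In this article we determine the leading constant for the model of \cite{CS}. We prove matching upper and lower bounds at each bulk energy, with no restriction on the size of the matrix.

\subsection{Main results}

Let $A \in (\R^{M \times M})^{N \times N}$ be a random symmetric block tridiagonal matrix with density proportional to $e^{-\frac{M}{4} \tr A^2}$. Thus the blocks $A_k = A_{k,k}$ are GOE matrices, the blocks $B_k = A_{k,k+1}$ have independent $N(0,M^{-1})$ entries, and the limiting spectrum is $[-2\sqrt3, 2\sqrt3]$. For $\lambda \in \R$, write
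\begin{equation*}
G = (A-\lambda)^{-1}, \qquad \kappa = \frac{12-\lambda^2}{9}, \qquad \gamma = \frac{1}{\kappa M}, \qquad \delta = \Big( \frac{\log M}{M} \Big)^{1/2},
\end{equation*}
where $\gamma$ is used only when $\kappa > 0$. Everywhere below, $0 < \ep < 1/2$ and $N$ is arbitrary. The positive constants $C$ and $c$ may change from line to line. They depend only on their subscripts, and the same goes for $O(\cdot)$.

\begin{theorem}
\label{t.main}
If $\kappa \geq \ep$, $0 < s \leq 1-\ep$, and $M \geq C_\ep$, then
\begin{equation*}
\frac1s \log \E \| G_{i,j} \|^s = - \Big( 1 - \frac{s}{2} + O_\ep(\delta) \Big) \frac{9\,|i-j|}{(12-\lambda^2) M} + O_\ep(\log M)
\end{equation*}
for all $1 \leq i, j \leq N$.
\end{theorem}

The decay rate obtained in \cite{CS} is $M^{-3-\ep}$, and the one in \cite{Drogin} is $cM^{-1}$. Our upper bound extends to the spectral edges and beyond:

\begin{theorem}
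\label{t.all}
If $|\lambda| \leq \ep^{-1}$, $\ep \leq s \leq 1-\ep$, and $M \geq C_\ep$, then
\begin{equation*}
\E \| G_{i,j} \|^s \leq M^{C_\ep} \exp \Big( - \frac{s (1-s/2) |i-j|}{(\max\{\kappa,0\} + \ep) M} \Big)
\end{equation*}
for all $1 \leq i, j \leq N$.
\end{theorem}

Define the localization length $\xi_M(\lambda)$, measured in blocks, by
\begin{equation*}
\xi_M(\lambda)^{-1} = - \lim_{N \to \infty} N^{-1} \E \log \| G_{1,N} \|.
\end{equation*}
The limit exists by subadditivity, using \eref{factor} below. Sending $s \to 0$ in \tref{main}, and applying Jensen's inequality in \tref{all}, we obtain
\begin{equation*}
\lim_{M \to \infty} \frac{\xi_M(\lambda)}{M} = \frac{\max\{12-\lambda^2,0\}}{9} \qquad \text{locally uniformly in } \lambda \in \R.
\end{equation*}

The same method describes the eigenvectors. Let $(\lambda_a,\psi^a)$ be the normalized eigenpairs of $A$, and let $r^a_k = |\psi^a_k|$ be the Euclidean norm of the $k$th block of $\psi^a$. We weight each eigenvector by its mass in block $i$ and condition on its eigenvalue. That is, we define a density $\rho_i$ of total mass $M$ and probability measures $\P^{i,\lambda}$ by
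\begin{equation}
\label{e.palm}
\E \sum_a (r^a_i)^2 f(\lambda_a, r^a) = \int_\R \rho_i(\lambda) \, \E^{i,\lambda} f(\lambda,r) \,d\lambda.
\end{equation}
We use the explicit version of $\P^{i,\lambda}$ given in \lref{law}. To account for the two ends of the matrix, let
\begin{equation*}
\delta_k = \delta + (1+\min\{k,N-k\})^{-1/2}.
\end{equation*}

\begin{theorem}
\label{t.shape}
If $\kappa \geq \ep$, $|s| \leq \ep^{-1}$, and $M \geq C_\ep$, then
\begin{equation*}
\log \E^{i,\lambda} (r_j/r_i)^s = - \big( s(1-s/2) + O_\ep(\delta) \big) \gamma |i-j| + O_\ep(\delta_i+\delta_j)
\end{equation*}
for all $1 \leq i,j \leq N$. Moreover, if $M \to \infty$ and $\min\{i,N-i\}/M \to \infty$, then the finite dimensional distributions under $\P^{i,\lambda}$ of
\begin{equation*}
x \mapsto \log ( r_{i+\lfloor x/\gamma \rfloor}/r_i )
\end{equation*}
converge to those of $\mathcal B(x) - |x|$, where $\mathcal B$ is a standard two-sided Brownian motion.
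\end{theorem}

The limit is the shape found by Rifkind and Vir\'ag \cite{RV} for the critical one dimensional random Schr\"odinger operator. The case $s=1$ computes the eigenfunction correlator: for a Borel set $J$ of energies with $\kappa \geq \ep$,
\begin{equation*}
\E \sum_{\lambda_a \in J} |\psi^a_i| |\psi^a_j| = \int_J \rho_i(\lambda) \, e^{-(1/2 + O_\ep(\delta)) \gamma |i-j| + O_\ep(1)} \,d\lambda.
\end{equation*}

\subsection{Drift of the block norms}

Let $\psi$ solve $(A-\lambda)\psi = 0$ away from the first block, and let $t_k = \log(|\psi_{k+1}|/|\psi_k|)$. The Kac--Rice formula writes the law of $t$ as an explicit Gaussian weight times a determinant. Changing variables from the disorder to the solution goes back to Kunz and Souillard \cite{KS}; see \cite{FSS} for a recent use of the Kac--Rice formula for eigenvectors. We never evaluate the determinant, and we use only two facts about it.

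First, it is a polynomial of bounded degree in the variables that couple to $\psi$ at any one block. It can therefore change probabilities by at most a factor $M^C$ per block, whereas the Gaussian weight is exponential in $M$. We show by convexity that the Gaussian weight is maximal at $t=0$ throughout the bulk. A Peierls argument then gives concentration of all local quantities. In particular,
\begin{equation*}
\kappa_k = \frac{|B_k \psi_{k+1}|^2 + |B_k^* \psi_k|^2 - \lambda \, \psi_k \cdot B_k \psi_{k+1}}{|\psi_k| |\psi_{k+1}|}
\end{equation*}
is close to $\kappa$.

Second, the determinant is exactly invariant under a rank one rescaling of $B_{k-1}$ and $B_k$. This rescaling combines the deformation of Drogin \cite{Drogin} with its mirror image. Drogin, building on the Mermin--Wagner argument of \cite{CPSS}, uses the deformation to bound fluctuations from below. We instead integrate by parts along it. When the law of $\psi$ is tilted by $|\psi_N|^s$, this yields
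\begin{equation*}
\E ( t_{k-1} + t_k + \log \kappa_k - \log \kappa_{k-1} ) \approx - \frac{2(1-s)}{\kappa M}.
\end{equation*}
The logarithms telescope, and integrating in $s$ gives \tref{main}.

\subsection{Remarks on optimality}

Since \tref{main} is two-sided, its rate cannot be improved at leading order for any $s \in (0,1)$ or any bulk energy. The factor $s(1-s/2)$ is that of a lognormal variable whose logarithm has mean equal to minus its variance, as in the scaling theory of disordered wires \cite{Beenakker}.

Two questions are not settled here. At the edges $\lambda = \pm 2\sqrt3$ we prove only $\xi_M(\lambda) = o(M)$, while the work of Sodin \cite{Sodin} suggests the order $M^{1/5}$. Also, our argument needs both the Gaussian law and the block structure, so it does not give the constant for the other entry distributions allowed in \cite{Drogin}.

\section{Preliminary bounds}

We begin with the random matrix estimates that we take from the literature.

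\begin{lemma}
\label{l.known}
Each moment of $\|A_k\|$ and $\|B_k\|$ is bounded uniformly in $M$. If $0<p<1$, then
\begin{align}
\label{e.diagonal}
& \E ( \|G_{k,k}\|^p \mid \text{all blocks except } A_k ) \leq C_p M, \\
\label{e.apriori}
& \E \|G_{i,j}\|^p \leq C_p M^{3/2}, \\
\label{e.norm}
\text{and} \quad & \P( \|A\| \geq 2\sqrt3 + \ep ) \leq e^{-c_\ep M} \quad \text{when } M \geq \max\{N,C_\ep\}.
\end{align}
\end{lemma}

\begin{proof}
By the Schur complement formula, $G_{k,k} = (A_k+H)^{-1}$ with $H$ symmetric and independent of $A_k$. For deterministic $H$, the bound $\P(\|(A_k+H)^{-1}\| \geq x) \leq CM/x$ is proved in \cite{APSSS}. This gives \eref{diagonal}. The Wegner estimate $\P(\|G_{i,j}\| \geq x) \leq CM^{3/2}/x$, for which see \cite{Schenker} or \cite[Section 2]{Drogin}, gives \eref{apriori}. By \cite[Theorem 1.1]{BvH}, an $n \times n$ symmetric matrix with independent centered Gaussian entries has expected norm at most $(2+\ep)\sigma + C_\ep \sigma_* \sqrt{\log n}$. Here $\sigma^2$ is the largest row sum of the variances and $\sigma_*^2$ is the largest variance. We have $\sigma^2 \leq 3+1/M$ and $\sigma_*^2 = 2/M$, so Gaussian concentration gives \eref{norm} and, with $N=2$, the moment bounds.
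\end{proof}

The next lemma is our only estimate for the determinant.

\begin{lemma}
\label{l.polynomial}
If $M \geq 2$, $n \leq 2M$, $P$ is a polynomial of degree at most $4$ on $\R^n$, and $g \in \R^n$ is a centered Gaussian vector with covariance at least $M^{-2}$, then
\begin{equation*}
|P(z)| \leq M^C (1+|z|)^4 \, \E |P(g)| \quad \text{for all } z \in \R^n.
\end{equation*}
\end{lemma}

\begin{proof}
After a linear change of variables of norm at most $M$, we may assume $g$ is standard. There are at most $M^C$ normalized Hermite polynomials of degree at most $4$, and each is bounded by $C(1+|z|)^4$. The coefficients of $P$ in this basis are at most $(\E P(g)^2)^{1/2}$, which is at most $C\,\E|P(g)|$ by hypercontractivity.
\end{proof}

We now reduce to the corner block. For a random matrix or vector $Y$, write $[Y]_s = (\E\|Y\|^s)^{1/s}$. Let $m_n(s)$ be the value of $[G_{1,n}]_s$ when $N=n$. Let $v \in \R^M$ be independent of $A$ and have independent $N(0,M^{-1})$ entries.

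\begin{lemma}
\label{l.corner}
If $|\lambda| \leq 2\ep^{-1}$, $0<s\leq 1-\ep$, and $M \geq 2$, then $\log m_1(s) = O_\ep(\log M)$ and
\begin{align}
\label{e.reduce}
& \log [G_{i,j}]_s = \log m_{|i-j|+1}(s) + O_\ep(\log M), \\
\label{e.vector}
& \log [G_{N,1} v]_s = \log m_N(s) + O_\ep(\log M), \\
\label{e.first}
& \E \big( |G_{1,1}v|^{\ep/2} |G_{N,1}v|^s \big) \leq M^{C_\ep} \E |G_{N,1}v|^s, \\
\label{e.submult}
\text{and} \quad & m_{n+n'+1}(s) \leq M^{C_\ep} m_n(s) m_{n'}(s).
\end{align}
\end{lemma}

\begin{proof}
Suppose $i \leq j$ and set $B_N=0$. Consider the sequences $(\psi_i,\dots,\psi_N)$ that satisfy $((A-\lambda)\psi)_k=0$ for $i<k\leq N$. Let $Q$ be the supremum of $|\psi_j|$ over those with $|\psi_i|+|B_i\psi_{i+1}| \leq 1$. Then $Q$ is measurable with respect to the $\sigma$-algebra $\mathcal F$ generated by $B_i, A_{i+1}, B_{i+1}, \dots, A_N$.

Write $G^{I}$ for the resolvent of the restriction of $A$ to an interval $I$ of blocks. Let $\Sigma = B_{i-1}^* G^{[1,i-1]}_{i-1,i-1} B_{i-1}$, with $\Sigma = 0$ if $i=1$. Almost surely, the above sequences are exactly those of the form $\psi_k = G_{k,i} z$, and
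\begin{equation*}
z = (A_i - \lambda - \Sigma)\psi_i + B_i \psi_{i+1}.
\end{equation*}
With $Y = 1+|\lambda|+\|A_i\|+\|\Sigma\|$ and $Y' = 1+Y\|G_{i,i}\|$, it follows that
\begin{equation*}
Q/Y \leq \|G_{j,i}\| \leq Q Y'.
\end{equation*}
The variable $Y$ is independent of $\mathcal F$, and $\E \log Y \leq C_\ep \log M$ by \lref{known}. Integrating first over $A_i$, with H\"older's inequality and \eref{diagonal}, and then over $\Sigma$, we find $\E( (Y')^{1-\ep/2} \mid \mathcal F) \leq M^{C_\ep}$. Jensen's inequality now gives
\begin{equation*}
\log [G_{j,i}]_s = \log [Q]_s + O_\ep(\log M),
\end{equation*}
uniformly in $s$. When $N=1$ we have $Q=1$, which gives the claim about $m_1$. In general, deleting the blocks to the left of $i$ does not change $Q$. By reflection we may then delete the blocks to the right of $j$. This proves \eref{reduce}.

For any fixed matrix $T$ we have $\E|Tv| \leq \|T\|$ and $\E \log |Tv| \geq \log \|T\| - C\log M$, which gives \eref{vector}. Taking $(i,j)=(1,N)$, the left side of \eref{first} is at most $\E( (Y')^{s+\ep/2} Q^s) \leq M^{C_\ep} \E Q^s$, and \eref{first} follows. Finally, for $1<k<N$ the resolvent identity gives
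\begin{equation}
\label{e.factor}
G_{1,N} = G^{[1,k-1]}_{1,k-1} \, B_{k-1} \, G_{k,k} \, B_k \, G^{[k+1,N]}_{k+1,N}.
\end{equation}
To obtain \eref{submult}, integrate over $A_k$ using \eref{diagonal} and note that the other four factors are independent.
\end{proof}

\section{The law of the block norms}

From now on $N \geq 2$. We call $1,\dots,N$ sites and $0,\dots,N-1$ edges, where edge $k$ joins $k$ to $k+1$. Edge $k$ carries a pair $\omega_k = (t_k,b_k) \in \R^2$, and site $k$ carries two vectors $x_k, y_{k-1} \in \R^{M-1}$. With the convention $e^{t_N} = b_N = 0$, define
\begin{equation}
\label{e.az}
a_k = \lambda - e^{t_k} b_k - e^{-t_{k-1}} b_{k-1} \quad \text{and} \quad z_k = - e^{t_k} x_k - e^{-t_{k-1}} y_{k-1}.
\end{equation}
Given also a symmetric block tridiagonal matrix $A'$ with blocks of size $M-1$, assemble
\begin{equation*}
A_k = \mat{ a_k & z_k^* \\ z_k & A'_{k,k} }, \qquad B_k = \mat{ b_k & y_k^* \\ x_k & A'_{k,k+1} }, \qquad v = \mat{ b_0 \\ y_0 }.
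\end{equation*}
The vector $x_N$ is unused and is kept only to make the notation uniform. Let $\ee \in \R^M$ be the first coordinate vector, and let $\psi_k = r_k \ee$, where $r_k>0$ and $r_{k+1}/r_k = e^{t_k}$. We treat two boundary conditions at once.
\begin{itemize}
\item In the \emph{driven} case, $r_0=1$ and $\omega_0$ is a variable. Then \eref{az} says that $(A-\lambda)\psi = (-v,0,\dots,0)$.
\item In the \emph{free} case, we freeze $\omega_0 = (+\infty,1)$ and normalize $r_1^2+\dots+r_N^2=1$. Then \eref{az} says that $(A-\lambda)\psi=0$.
\end{itemize}
The Gaussian energy is
\begin{equation*}
H = \frac14 \tr (A')^2 + \sum_{k=1}^N \Big( \frac{a_k^2}{4} + \frac{b_{k-1}^2 + |x_k|^2 + |y_{k-1}|^2 + |z_k|^2}{2} \Big).
\end{equation*}
Put $p_k = e^{t_k/2} x_k$ and $q_k = e^{-t_k/2} y_k$. Let $K$ be the symmetric matrix of the quadratic form
\begin{equation}
\label{e.K}
\phi \cdot (A'-\lambda) \phi - \sum_{k=0}^{N-1} b_k g_k^2 + 2 \sum_{k=1}^{N-1} g_k \, p_k \cdot \phi_k - 2 \sum_{k=0}^{N-1} g_k \, q_k \cdot \phi_{k+1}
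\end{equation}
in the variables $g_0,\dots,g_{N-1} \in \R$ and $\phi_1,\dots,\phi_N \in \R^{M-1}$. Given real numbers $\theta_k$, let $\P_\theta$ be the probability measure on $(\omega,x,y,A')$ with density proportional to
\begin{equation}
\label{e.density}
e^{\theta \cdot t} \, |\det K| \, e^{-MH},
\end{equation}
provided this is integrable. In the free case, the term $k=0$ is omitted from $\theta \cdot t$.

\begin{lemma}
\label{l.law}
If $r_0 = 1$ and $r_k = |G_{k,1}v|$, then the law of $(\log (r_{k+1}/r_k))_k$ is the law of $t$ under the driven measure $\P_\theta$ with all $\theta_k=-1$. The identity \eref{palm} holds with $\P^{i,\lambda}$ equal to the law of $r$ under the free measure $\P_\theta$ with $\theta_k=1$ for $k<i$ and $\theta_k=-1$ for $k \geq i$.
\end{lemma}

\begin{proof}
We first compute two determinants. Evaluate the quadratic form of $A-\lambda$ on the vector with blocks $(r_k f_k, \phi_k)$, and set $f_0=0$. By \eref{az}, the result is \eref{K} with $g_k = \sqrt{r_k r_{k+1}} \, (f_{k+1}-f_k)$. The map $(r_{k+1} f_{k+1})_k \mapsto (g_k)_k$ is triangular with diagonal entries $e^{-t_k/2}$. In the driven case, this gives
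\begin{equation}
\label{e.detdriven}
\det(A-\lambda) = r_N^{-1} \det K.
\end{equation}
In the free case $q_0=0$, so the variable $g_0$ contributes only a factor $-1$ to $\det K$. The same computation with $f_1=0$ shows that the first diagonal cofactor of $A-\lambda$ is $-(r_1/r_N)\det K$. Since the adjugate of $A-\lambda$ is $\det((A-\lambda)|_{\psi^\perp}) \psi \psi^*$, we obtain
\begin{equation}
\label{e.detfree}
|\det((A-\lambda)|_{\psi^\perp})| = (r_1 r_N)^{-1} |\det K|.
\end{equation}

Next we use the Kac--Rice formula \cite[Theorem 6.2]{AW}. It applies to a smooth Gaussian field $F$ from an open subset of $\R^n$ to $\R^n$ whose value at each point has a density and whose zeros are almost surely nondegenerate. It says that the intensity of the zeros at $\psi$ is the density of $F(\psi)$ at $0$ times $\E(|\det DF(\psi)| \mid F(\psi)=0)$.

Take $F(\psi) = (A-\lambda)\psi + (v,0,\dots,0)$ on the set where no block of $\psi$ vanishes. Almost surely its only zero is $(-G_{k,1}v)_k$. The law of $(A,v)$ is invariant under an orthogonal change of basis in each block, so it suffices to compute the intensity at $\psi_k = r_k \ee$. At this point, $F$ is an affine function of the columns $A_k \ee$ with Jacobian $\prod r_k^M$, and $F=0$ is the equation \eref{az}. The intensity is therefore a constant multiple of
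\begin{equation*}
\prod_k r_k^{-M} \int |\det(A-\lambda)| \, e^{-MH} \,db \,dx \,dy \,dA'.
\end{equation*}
Polar coordinates contribute $\prod r_k^{M-1} dr_k$, and $\prod r_k^{-1} dr_k = dt$. The first claim follows from \eref{detdriven}.

For the second claim, take $F(\lambda,\psi) = (A-\lambda)\psi$ with $\psi$ in the unit sphere, and work in charts. The zeros are $(\lambda_a,\pm\psi^a)$, and they are nondegenerate because the spectrum is almost surely simple. Almost surely no block of an eigenvector vanishes. Indeed, as the $B_k$ are invertible, a vanishing block would have to be an interior one, and the independent matrices on its two sides would share an eigenvalue. The Jacobian of $F$ at a zero is the left side of \eref{detfree}. Surface measure on $\{r_1^2+\dots+r_N^2=1\}$, divided by $\prod r_k$, is $dt_1 \cdots dt_{N-1}$. The previous computation thus applies, and it remains to note that $r_i^2/(r_1r_N) = e^{\theta \cdot t}$.
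\end{proof}

We call $\theta$ \emph{admissible} if $|\theta_k| \leq \ep^{-1}$ for all $k$ and, in the driven case, $\theta_0 \leq -\ep$.

\section{Concentration bounds}

Set $\mu_k = (e^{t_k}, e^{-t_{k-1}})^* \in \R^2$ and
\begin{equation*}
w_k = 1+e^{2t_k}+e^{-2t_{k-1}}, \qquad u_k = \log (w_k/3), \qquad T_k = (1+\mu_k\mu_k^*)^{-1/2}.
\end{equation*}
Define $X_k \in \R^{(M-1)\times 2}$ by $(x_k,y_{k-1}) = X_k T_k$. This substitution has Jacobian $w_k^{-(M-1)/2}$, and it turns $|x_k|^2+|y_{k-1}|^2+|z_k|^2$ into $\tr X_k^* X_k$. Take as reference the product of Lebesgue measure in $\omega$, the law of independent $N(0,M^{-1})$ entries in $X$, and the Gaussian law in $A'$. The density of $\P_\theta$ is then proportional to
\begin{equation}
\label{e.density2}
e^{\theta \cdot t} \, |\det K| \, e^{-M\Phi(\omega)} \prod_k w_k^{1/2},
\end{equation}
where
\begin{equation}
\label{e.action}
\Phi(\omega) = \sum_k \Big( \frac{u_k}{2} + \frac{a_k^2}{4} + \frac{b_{k-1}^2}{2} - \frac{\lambda^2}{12} \Big).
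\end{equation}
Write $b_* = \lambda/3$, $\omega_* = (0,b_*)$, $t^\pm = \max\{\pm t,0\}$, and $\cost{t} = \min\{|t|,t^2\}$.

We first show that, without boundary, $\Phi$ is minimized by the constant configuration $\omega_*$.

\begin{lemma}
\label{l.action}
Let $n \geq 3$ and $\omega \in (\R^2)^{\Z/n\Z}$. Define $\Phi$ by summing \eref{action} over the cycle, and let
\begin{equation*}
\mathcal D = \sum_k \big( \cost{t_k} + (b_k-b_*)^2 + (a_k-b_*)^2 \big).
\end{equation*}
If $\kappa \geq \ep$, then $\Phi \geq c_\ep \mathcal D$. If $0<\eta\leq1$ and $|\kappa| \leq c\eta^3$, then $\Phi \geq c \eta^3 \mathcal D - C \eta^4 n$.
\end{lemma}

\begin{proof}
Let $L = \sum u_k$. The number $u_k$ is the logarithm of the average of the exponentials of $0$, $2t_k$, and $-2t_{k-1}$. It exceeds the average $\frac23(t_k-t_{k-1})$ of these three numbers by at least $c\cost{t_k}$. Therefore
\begin{equation}
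\label{e.L}
L \geq c \sum_k \cost{t_k}.
\end{equation}
For $h=(a,b)$, write $\|h\|^2 = \sum (a_k^2/4+b_k^2/2)$ and $\Psi(h) = \|h\|^2 - n\lambda^2/12$, so that $\Phi = L/2+\Psi(h)$.

\emph{Step 1: a lower bound on $\Psi$.} Let $(S\xi)_k = \xi_{k-1}+\xi_k+\xi_{k+1}$, $U = \diag(u_k)$, and $W = W_\tau = 3e^{\tau U}$ for $0 \leq \tau \leq 1$. We have
\begin{equation}
\label{e.forms}
\xi \cdot (W \pm S) \xi = \sum_k (e^{\tau t_k} \xi_k \pm e^{-\tau t_k} \xi_{k+1})^2 + \sum_k (\Delta_k + 1 \pm 1) \xi_k^2,
\end{equation}
where
\begin{equation*}
\Delta_k = 3e^{\tau u_k} - 1 - e^{2\tau t_k} - e^{-2\tau t_{k-1}}.
\end{equation*}
Concavity of $x \mapsto x^\tau$ gives $\Delta_k \geq 0$. Hence $W+S$ is positive definite, and we may define $\nu = (W+S)^{-1}\one$ and $g(\tau) = \one \cdot \nu$. Multiply the equation for $a_k$ in \eref{az} by $\lambda \xi_k$, sum over $k$, and apply Young's inequality. By \eref{forms} with $\tau=1$, this gives
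\begin{align*}
\lambda^2 \, \one \cdot \xi & = \lambda \sum_k \big( a_k \xi_k + b_k (e^{t_k}\xi_k + e^{-t_k}\xi_{k+1}) \big) \\
& \leq \|h\|^2 + \tfrac12 \lambda^2 \, \xi \cdot (W_1+S)\xi.
\end{align*}
Optimizing in $\xi$ yields $\|h\|^2 \geq \lambda^2 g(1)/2$.

At $\tau=0$ we have $\nu = \one/6$, so $g(0)=n/6$ and $g'(0) = -\nu \cdot WU\nu = -L/12$. With $\xi = U\nu$,
\begin{equation*}
g'' = 2 \, W\xi \cdot (W+S)^{-1} W\xi - \xi \cdot W\xi \geq \tfrac12 \, \xi \cdot (W-S)\xi \geq \tfrac12 \sum_k \Delta_k u_k^2 \nu_k^2.
\end{equation*}
The first inequality is $y \cdot (W+S)^{-1} y \geq y \cdot \xi - \frac14 \xi \cdot (W+S)\xi$ with $y=W\xi$, and the second is \eref{forms}. By Taylor's formula,
\begin{equation}
\label{e.psi}
\Psi(h) \geq -\frac{\lambda^2}{24} L + \mathcal R \quad \text{and} \quad \Phi \geq \frac{3\kappa}{8} L + \mathcal R,
\end{equation}
where
\begin{equation*}
\mathcal R = \frac{\lambda^2}{4} \int_0^1 (1-\tau) \sum_k \Delta_k u_k^2 \nu_k^2 \,d\tau \geq 0.
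\end{equation*}

\emph{Step 2: the bulk.} Let $h_*$ have all entries equal to $b_*$. Keeping $t$ fixed, let $\hat b_k = b_*$ if $|t_k| \leq 1$ and $\hat b_k=0$ otherwise. Define $\hat a$ by \eref{az} and set $\hat h = (\hat a,\hat b)$. Then \eref{L} gives
\begin{equation*}
\Psi(\hat h) = \|\hat h-h_*\|^2 + b_* \sum_k \hat b_k (1-\cosh t_k) \leq \|\hat h - h_*\|^2 \leq CL.
\end{equation*}
The midpoint of $h$ and $\hat h$ also satisfies \eref{az}, so \eref{psi} applies to it. The parallelogram law gives
\begin{equation*}
\|h-\hat h\|^2 = 2\Psi(h) + 2\Psi(\hat h) - 4\Psi\big( (h+\hat h)/2 \big) \leq 2\Phi + CL.
\end{equation*}
Consequently,
\begin{equation}
\label{e.DL}
\mathcal D \leq 16 \Phi + CL.
\end{equation}
If $\kappa \geq \ep$, then $L \leq C_\ep \Phi$ by \eref{psi}, and the first claim follows.

\emph{Step 3: the spectral edge.} Here we need the remainder $\mathcal R$. The vector $\nu$ is the unique solution of
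\begin{equation*}
\nu_k = \frac{1-\nu_{k-1}-\nu_{k+1}}{1+3e^{\tau u_k}}.
\end{equation*}
If $\tau \leq 1/3$, then the denominators exceed $3$, because $u_k \geq -\log 3$. The right side then maps $[0,1/3]^n$ to itself, so $\nu$ lies in this cube. In particular, $\nu_k \geq e^{-\tau u_k}/12$ when $u_k>0$. Concavity also gives
\begin{equation*}
\Delta_k \geq 3e^{\tau u_k} - 1 - 2 \big( (3e^{u_k}-1)/2 \big)^\tau.
\end{equation*}
If $0<u_k\leq 20$ and $1/6 \leq \tau \leq 1/3$, the right side is at least $cu_k^2$ by strict concavity. If $u_k>20$ and $1 \leq \tau u_k \leq 2$, it is at least $e(3-2(3/2)^{1/10})-1 \geq 1$. Since $\lambda^2$ is close to $12$, we obtain
\begin{equation*}
\mathcal R \geq c \sum_k \min\{ (u_k^+)^4, u_k^+ \} \geq c\eta^3 (L - \eta n).
\end{equation*}
If $|\kappa|/\eta^3$ is small enough, then \eref{psi} gives $L \leq C\eta^{-3}\Phi + C\eta n$. Inserting this in \eref{DL} proves the second claim.
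\end{proof}

We return to $\P_\theta$. For $1 \leq k \leq N-1$ and $1 \leq l \leq N$, define
\begin{equation*}
D_k = \cost{t_k} + (b_k-b_*)^2 \quad \text{and} \quad D'_l = \cost{\|X_l^* X_l - 1\|}.
\end{equation*}
In the driven case, we add $t_0^- + b_0^2$ to $D_1$.

Given an interval $I \subseteq [1,N-1]$ of edges, let $J$ be the set of their endpoints. Let $\bar I = I \cup \{0\}$ if $1 \in I$ and we are in the driven case, and let $\bar I = I$ otherwise. The \emph{interior} variables are $\omega_k$ for $k \in \bar I$ and $X_l$ for $l \in J$. Let $\mathcal F_I$ be generated by all the other variables, including $A'$, and put
\begin{equation*}
D_I = \sum_{k \in I} D_k + \sum_{l \in J} D'_l.
\end{equation*}
The \emph{neighbors} of $I$ are the edges of $[1,N-1] \setminus I$ adjacent to $I$.

\begin{lemma}
\label{l.interval}
Let $\theta$ be admissible.

\emph{(i)} If $\kappa \geq \ep$ and $M \geq C_\ep$, then \eref{density} is integrable. Let $0<d\leq1$. Set $\beta=1$ if $I$ contains $1$ or $N-1$, and $\beta = d$ otherwise. On the event that $D_k \leq d$ for every neighbor $k$ of $I$,
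\begin{equation*}
\E_\theta ( e^{c_\ep M D_I} \mid \mathcal F_I ) \leq M^{C_\ep |I|} e^{C_\ep M \beta}.
\end{equation*}

\emph{(ii)} If $0<\eta\leq1$, $|\kappa| \leq c\eta^3$, $N \geq \eta^{-4}$, and $M \geq C_{\ep,\eta}$, then \eref{density} is integrable and $\E_\theta D_{[1,N-1]} \leq C\eta N$.
\end{lemma}

\begin{proof}
We start with (i). Let $\omega^\circ$ be obtained from $\omega$ by replacing $\omega_k$ with $\omega_*$ for $k \in \bar I$.

\emph{Step 1: the action.} We claim that
\begin{equation}
\label{e.gain}
\Phi(\omega) - \Phi(\omega^\circ) \geq c_\ep \sum_{k \in I} D_k - C_\ep \beta.
\end{equation}
Define $\tilde\omega$ on a cycle of length $N+3$ as follows. Set $\tilde\omega_k = \omega_k$ for $k \in I$. If $N-1 \in I$, set $\tilde\omega_N = (0,0)$. If $1 \in I$, set
\begin{equation*}
\tilde t_0 = - t_0^- - \log(1+|b_0|) \quad \text{and} \quad \tilde b_0 = e^{\tilde t_0 - t_0} b_0.
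\end{equation*}
On all other edges, set $\tilde\omega_k = \omega_*$. A tilde marks quantities computed from $\tilde\omega$. The action on the cycle vanishes at the constant configuration $\omega_*$. Thus $\Phi(\omega)-\Phi(\omega^\circ)$ and $\tilde\Phi$ differ only by terms at the two ends of $I$, which we now bound.

Suppose $I$ has a left neighbor $k$. The discrepancy at this end is the mixed second difference of $u_{k+1}/2+a_{k+1}^2/4$ in the variables $\omega_k$ and $\omega_{k+1}$, based at $(\omega_*,\omega_*)$. For $u_{k+1}$ this difference is $O(|t_k| \min\{1,|t_{k+1}|\})$, since $|t_k| \leq 1$. For $a_{k+1}^2/4$ it equals
\begin{equation*}
-\tfrac12 (e^{-t_k}b_k - b_*)(\tilde a_{k+1}-b_*).
\end{equation*}
Both are $O((d\tilde{\mathcal D})^{1/2})$. A right neighbor is handled in the same way.

If $N-1 \in I$, then $\tilde a_N = a_N$ and $0 \leq \tilde u_N-u_N \leq \log 2$, so the discrepancy at the right end is $O(1)$. If $1 \in I$, then $\tilde a_1=a_1$ and $\tilde w_1 \leq 2(1+|b_0|)^2 w_1$. Moreover $\tilde t_0 \leq 0$ and $|\tilde b_0| \leq 1$, so $\tilde u_0$ and $\tilde a_0$ are bounded. The left end therefore contributes at least
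\begin{equation*}
b_0^2/2 - \log(1+|b_0|) - C \geq b_0^2/4 - C
\end{equation*}
to $\Phi(\omega)-\Phi(\omega^\circ)-\tilde\Phi$. Now apply \lref{action}, absorb the terms $(d\tilde{\mathcal D})^{1/2}$ by Young's inequality, and use $\cost{\tilde t_0} \geq t_0^- - 1$ when $1 \in I$. This proves \eref{gain}.

\emph{Step 2: the determinant.} By \eref{density2}, the conditional density of the interior variables is proportional to
\begin{equation*}
\varrho = |\det K| \, e^{-M(\Phi(\omega)-\Phi(\omega^\circ))} \prod_{k \in \bar I} e^{\theta_k t_k} \prod_{l \in J} w_l^{1/2}.
\end{equation*}
Let $Z_0$ be the integral of $\varrho$ over all the interior $X_l$ and over the box where $|t_k|, |b_k-b_*| \leq M^{-1}$ for $k \in \bar I$. On this box, $w_l \leq C$ for $l \in J$ and $\varrho \geq e^{-C_\ep |I|} |\det K|$.

The interior variables enter $K$ only through $b_k$ for $k \in \bar I$ and the pairs $(p_l,q_{l-1})$ for $l \in J$. Here $p_N$ is omitted, as is $q_0$ in the free case. By \eref{K}, $\det K$ is affine in each $b_k$ and has degree at most $4$ in each pair. Fix $t$ in the box and sample $b$ uniformly from the box. Under the reference measure, the pairs are independent Gaussian vectors with covariance at least $c/M$. Apply \lref{polynomial} to each pair in turn. For each $b_k$, use that an affine function is bounded at $b$ by $CM(1+|b|)$ times the average of its absolute value over $[b_*-M^{-1},b_*+M^{-1}]$. After averaging over $t$ in the box, we find that
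\begin{equation*}
|\det K| \leq M^{C_\ep |I|} Z_0 \prod_{k \in \bar I} (1+|b_k|) \prod_{l \in J} (1+|p_l|+|q_{l-1}|)^4
\end{equation*}
for all values of the interior variables.

\emph{Step 3: integration.} We have $|p_l|, |q_{l-1}| \leq w_l^{1/4} \|X_l\|$ and $u_l \leq 2t_l^+ + 2t_{l-1}^-$. Together with \eref{gain} and admissibility, this gives
\begin{equation*}
\frac{\varrho}{Z_0} \leq M^{C_\ep |I|} \exp \Big( C_\ep M\beta - (c_\ep M - C_\ep) \sum_{k \in I} D_k - \ep t_0^+ \Big) \prod_{l \in J} (1+\|X_l\|)^4,
\end{equation*}
where the term $\ep t_0^+$ is present only if $0 \in \bar I$. Bernstein's inequality for the entries of the $2 \times 2$ matrix $X_l^* X_l$ shows that $(1+\|X_l\|)^4 e^{cMD'_l}$ has Gaussian expectation at most $C$. Multiply the last display by $e^{c_\ep M D_I}$, with a smaller $c_\ep$, and integrate. Since $Z_0 \leq \int \varrho$, we obtain the bound in (i). For $I=[1,N-1]$, the last display also proves integrability, because $Z_0$ grows at most polynomially in $A'$.

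For (ii), take $I=[1,N-1]$, which has no neighbors. By the second part of \lref{action}, the right side of \eref{gain} becomes $c\eta^3 \sum D_k - C - C\eta^4 N$. Steps 2 and 3 then give
\begin{equation*}
\E_\theta e^{c\eta^3 M D_I} \leq M^{C_\ep N} e^{CM + C\eta^4 MN},
\end{equation*}
and we conclude by Jensen's inequality.
\end{proof}

The local quantities that we need are
\begin{equation*}
\zeta_k = (t_k, b_k, |x_k|^2, |y_k|^2) \quad \text{and} \quad \zeta_* = (0,b_*,\tfrac23,\tfrac23).
\end{equation*}
For $2 \leq l \leq N-1$, the diagonal entries of $T_l^2 = 1-\mu_l\mu_l^*/w_l$ are Lipschitz functions of $(t_{l-1},t_l)$ and equal $2/3$ at the origin. Since $\|T_l\| \leq 1$, it follows that
\begin{equation}
\label{e.zeta}
\cost{|\zeta_k-\zeta_*|} \leq C (D_{k-1}+D_k+D_{k+1}+D'_k+D'_{k+1}) \quad \text{for } 2 \leq k \leq N-2.
\end{equation}
A Peierls argument controls the right side at each individual edge.

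\begin{lemma}
\label{l.local}
If $\kappa \geq \ep$, $\theta$ is admissible, $M \geq C_\ep$, $1 \leq k \leq N-1$, and $x \geq 0$, then
\begin{equation*}
\P_\theta ( D_k + D'_k + D'_{k+1} \geq C_\ep \delta_k^2 + x ) \leq e^{-c_\ep M x}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $d = \min\{1,\Gamma\delta_k^2\}$, where $\Gamma$ is a large constant depending on $\ep$. Consider the largest interval in $[1,N-1]$ that contains $k$ and whose other edges $l$ all have $D_l>d$. If this interval is $I$ and $|I|=n$, then the neighbors $l$ of $I$ have $D_l \leq d$, and
\begin{equation*}
D_I \geq D_k+D'_k+D'_{k+1} + (n-1)d.
\end{equation*}
By \lref{interval}, the probability that the interval is $I$ and $D_k+D'_k+D'_{k+1} \geq y$ is at most
\begin{equation*}
M^{C_\ep n} \exp \big( C_\ep M \beta - c_\ep M (y+(n-1)d) \big).
\end{equation*}
For large $M$ we have $d \geq \Gamma\delta^2$, that is, $\log M \leq Md/\Gamma$. If $\beta \neq d$, then $d=\Gamma\delta_k^2$ and $n \geq \min\{k,N-k\} \geq \delta_k^{-2}/2$. So $\beta \leq d+2nd/\Gamma$ in all cases. For large $\Gamma$, the last display is thus at most $M^{-n} e^{C_\ep Md - c_\ep My}$. At most $n$ intervals of length $n$ contain $k$, and summing over $I$ proves the lemma.
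\end{proof}

\section{Drift computation}

For $2 \leq k \leq N-1$, let $V_k$ be the generator of the flow
\begin{gather*}
(t_{k-1},t_k) \mapsto (t_{k-1}+\tau,t_k+\tau), \\
(b_k,y_k) \mapsto e^{\tau} (b_k,y_k), \qquad (b_{k-1},x_{k-1}) \mapsto e^{-\tau} (b_{k-1},x_{k-1}),
\end{gather*}
which fixes the other coordinates of $(\omega,x,y,A')$. These flows commute, and $V_k$ acts on $(\zeta_{k-1},\zeta_k)$ as an affine vector field. In our coordinates, the quantity $\kappa_k$ from the introduction is
\begin{equation*}
\kappa_k = e^{t_k} (b_k^2+|x_k|^2) + e^{-t_k} (b_k^2+|y_k|^2) - \lambda b_k.
\end{equation*}
It is a smooth function of $\zeta_k$, and its value at $\zeta_*$ is $\frac29\lambda^2+\frac43-\frac13\lambda^2 = \kappa$. Let $R_k^\pm = e^{\pm t_k}\kappa_k$ and
\begin{equation*}
\sigma_k = M (R_k^+ - R_{k-1}^-) - \theta_{k-1} - \theta_k.
\end{equation*}
Differentiating along the flows gives
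\begin{equation}
\label{e.derivatives}
\begin{aligned}
V_k R_k^+ & = 2R_k^+ + 2e^{2t_k} b_k^2, & V_{k+1} R_k^+ & = -2b_k^2, \\
V_k R_{k-1}^- & = -2R_{k-1}^- - 2e^{-2t_{k-1}} b_{k-1}^2, \qquad & V_{k-1} R_{k-1}^- & = 2b_{k-1}^2.
\end{aligned}
\end{equation}

The determinant drops out of the following integration by parts formula.

\begin{lemma}
\label{l.parts}
Assume the hypotheses of either part of \lref{interval}. Let $f$ be a smooth function of $(t,\zeta)$ that vanishes unless $(\zeta_{k-1},\zeta_k)$ lies in a compact set. If $f$ and $V_k f$ are bounded by a multiple of $1+|t|$, then
\begin{equation*}
\E_\theta (V_k f) = \E_\theta (\sigma_k f).
\end{equation*}
\end{lemma}

As usual, $t_0$ is omitted from $t$ in the free case.

\begin{proof}
The flow preserves Lebesgue measure. It multiplies $b_k$ by $e^\tau$ and $p_k,q_k$ by $e^{\tau/2}$. It multiplies $b_{k-1}$ by $e^{-\tau}$ and $p_{k-1},q_{k-1}$ by $e^{-\tau/2}$. In \eref{K}, this amounts to scaling $g_k$ by $e^{\tau/2}$ and $g_{k-1}$ by $e^{-\tau/2}$. Hence $\det K$ is invariant.

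The flow also fixes $a_l$ and $z_l$ for $l \neq k$. Writing $\alpha = e^{t_k}b_k$ and $\alpha' = e^{-t_{k-1}}b_{k-1}$, we have
\begin{align*}
V_k (a_k^2/4) & = (\lambda-\alpha-\alpha')(\alpha'-\alpha) = (\alpha^2-\lambda\alpha) - (\alpha'^2-\lambda\alpha'), \\
V_k (|z_k|^2/2) & = e^{2t_k}|x_k|^2 - e^{-2t_{k-1}}|y_{k-1}|^2.
\end{align*}
The remaining terms of $H$ have derivative $b_k^2+|y_k|^2-b_{k-1}^2-|x_{k-1}|^2$. Adding these gives $V_k H = R_k^+-R_{k-1}^-$. So $-\sigma_k$ is the logarithmic derivative of \eref{density} along the flow, and it depends only on $(\zeta_{k-1},\zeta_k)$. Change variables by the flow and differentiate at $\tau=0$. Dominated convergence applies because $\E_\theta|t|<\infty$, by Step 3 in the proof of \lref{interval}.
\end{proof}

We choose the test function so that the resulting identities telescope.

\begin{lemma}
\label{l.drift}
If $\kappa \geq \ep$, $\theta$ is admissible, $M \geq C_\ep$, $1 \leq i<j \leq N$, and $\theta_i=\dots=\theta_{j-1}$, then
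\begin{equation*}
\E_\theta \log(r_j/r_i) = (\theta_i + O_\ep(\delta)) \gamma (j-i) + O_\ep(\delta_i+\delta_j).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\ell_k$ be the logarithm of the point of $[\kappa/2,2\kappa]$ nearest to $\kappa_k$. By \lref{local} and \eref{zeta}, we have $\E_\theta|\zeta_k-\zeta_*| \leq C_\ep\delta_k$ for $2 \leq k \leq N-2$, and
\begin{equation}
\label{e.ends}
(\E_\theta t_k^2)^{1/2} + \E_\theta |\ell_k-\log\kappa| \leq C_\ep \delta_k \quad \text{for } 1 \leq k \leq N-1.
\end{equation}

Let $0 \leq \chi \leq 1$ be a smooth compactly supported function of $(\zeta_{k-1},\zeta_k)$. We choose it equal to $1$ within distance $c_\ep$ of $(\zeta_*,\zeta_*)$, and supported where $\kappa_{k-1}$ and $\kappa_k$ lie in $[\kappa/2,2\kappa]$. Define
\begin{equation*}
f = \chi \int_0^1 \frac{d\tau}{\tau R_k^+ + (1-\tau) R_{k-1}^-}.
\end{equation*}
Then
\begin{equation*}
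(R_k^+-R_{k-1}^-) f = \chi \log (R_k^+/R_{k-1}^-) = \chi \, (t_{k-1}+t_k+\ell_k-\ell_{k-1}).
\end{equation*}
Both $f$ and $V_k f$ are $C_\ep$-Lipschitz functions of $(\zeta_{k-1},\zeta_k)$. At $(\zeta_*,\zeta_*)$ we have $f=1/\kappa$ and, by \eref{derivatives},
\begin{equation*}
V_k f = -\frac{V_k R_k^+ + V_k R_{k-1}^-}{2\kappa^2} = 0.
\end{equation*}
For $3 \leq k \leq N-2$, \lref{parts} therefore gives
\begin{equation*}
M \, \E_\theta \big( \chi \, (t_{k-1}+t_k+\ell_k-\ell_{k-1}) \big) = \frac{\theta_{k-1}+\theta_k}{\kappa} + O_\ep(\delta_k).
\end{equation*}
If $\delta_k$ is at most a small constant $c'_\ep$, then $\P_\theta(\chi \neq 1) \leq Ce^{-c_\ep M}$ by \lref{local} and \eref{zeta}. Using \eref{ends} and the Cauchy--Schwarz inequality to remove $\chi$, we obtain
\begin{equation}
\label{e.step}
\E_\theta (t_{k-1}+t_k+\ell_k-\ell_{k-1}) = (\theta_{k-1}+\theta_k)\gamma + O_\ep(\delta_k/M).
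\end{equation}

Only $O_\ep(1)$ sites have $\delta_k>c'_\ep$, and at these \eref{step} holds with error $O_\ep(1)$ by \eref{ends}. If such a site lies between $i$ and $j$, then $\delta_i+\delta_j>c'_\ep$, so these errors are acceptable. Now sum \eref{step} over $i<k<j$. The left sides add up to
\begin{equation*}
\E_\theta \big( 2\log(r_j/r_i) - t_i - t_{j-1} + \ell_{j-1} - \ell_i \big),
\end{equation*}
and the last four terms contribute $O_\ep(\delta_i+\delta_j)$ by \eref{ends}. To conclude, note that $\gamma \leq C_\ep\delta$ and
\begin{equation*}
\frac1M \sum_{i<k<j} \delta_k \leq \frac{\delta(j-i) + C\sqrt{j-i}}{M} \leq C\delta \, (1+\gamma(j-i)). \qedhere
\end{equation*}
\end{proof}

The two bulk theorems follow by integrating in $\theta$.

\begin{proof}[Proof of \tref{main}]
By \lref{corner}, it suffices to prove
\begin{equation*}
s^{-1}\Lambda(s) = -(1-s/2+O_\ep(\delta))\gamma(N-1) + O_\ep(\log M)
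\end{equation*}
for $N \geq 2$, where $\Lambda(s) = \log \E|G_{N,1}v|^s$. By \lref{law}, tilting by $|G_{N,1}v|^s = r_N^s$ gives the law of $t$ under the driven measure with all $\theta_k=s-1$. This $\theta$ is admissible, and
\begin{equation*}
\Lambda'(s) = \E_\theta t_0 + \E_\theta \log(r_N/r_1).
\end{equation*}
The estimate \eref{first} says that $\E_\theta e^{\ep t_0/2} \leq M^{C_\ep}$. \lref{local} gives $\E_\theta t_0^- \leq \E_\theta D_1 \leq C_\ep$. Hence $\E_\theta t_0 = O_\ep(\log M)$, and \lref{drift} yields
\begin{equation*}
\Lambda'(s) = (s-1+O_\ep(\delta))\gamma(N-1) + O_\ep(\log M)
\end{equation*}
uniformly for $0<s\leq1-\ep$. Integrate from $\Lambda(0)=0$.
\end{proof}

\begin{proof}[Proof of \tref{shape}]
Take $m$ disjoint intervals of edges, each lying on one side of site $i$, with lengths $n_1,\dots,n_m$. Let $Y_l$ be the increment of $\log r$ across the $l$th interval, in the direction away from $i$. Let $|s_l| \leq \ep^{-1}$ and $0\leq\tau\leq1$. By \lref{law}, tilting $\P^{i,\lambda}$ by $e^{\tau\sum s_l Y_l}$ gives a free measure $\P_\theta$. On the $l$th interval, $\theta_k = \tau s_l-1$ if the interval is to the right of $i$, and $\theta_k = 1-\tau s_l$ if it is to the left. In both cases, \lref{drift} with $\ep/2$ in place of $\ep$ gives
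\begin{equation*}
\E_\theta Y_l = (\tau s_l-1+O_\ep(\delta))\gamma n_l + O_\ep(\bar\delta),
\end{equation*}
where $\bar\delta$ is the largest value of $\delta_k$ at an endpoint of one of the intervals. Integrating in $\tau$,
\begin{equation*}
\log \E^{i,\lambda} e^{\sum s_l Y_l} = \sum_l \big( s_l^2/2-s_l+O_\ep(\delta) \big) \gamma n_l + O_\ep(m\bar\delta).
\end{equation*}
The case $m=1$ is the first claim. In the limit of the second claim, $\bar\delta \to 0$. Since $\ep$ may be decreased, the joint moment generating function of the increments converges everywhere to that of the increments of $\mathcal B(x)-|x|$.
\end{proof}

Near the spectral edges, $\kappa_k$ need not be positive, and we use \lref{parts} to bound a variance instead.

\begin{lemma}
\label{l.variance}
If $0<\eta\leq c$, $|\kappa| \leq c\eta^3$, $N \geq \eta^{-4}$, $M \geq C_{\ep,\eta}$, and $\theta$ is admissible, then the driven measure satisfies
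\begin{equation*}
\Var_\theta (\log r_N) \geq \frac{cN}{\eta^{1/2} M}.
\end{equation*}
\end{lemma}

\begin{proof}
By \lref{interval}(ii), \eref{zeta}, and the Cauchy--Schwarz inequality,
\begin{equation}
\label{e.average}
\sum_{k=2}^{N-2} \E_\theta |\zeta_k-\zeta_*| \leq C\eta^{1/2} N.
\end{equation}
Let $\chi_k = \chi(\zeta_{k-1}-\zeta_*,\zeta_k-\zeta_*)$, where $0\leq\chi\leq1$ is a fixed smooth compactly supported function equal to $1$ near the origin. With all sums over indices in $[3,N-2]$, define
\begin{equation*}
Z = \sum_k (\chi_k\sigma_k - V_k\chi_k).
\end{equation*}
\lref{parts} gives $\E_\theta(Zf) = \sum_k \E_\theta(\chi_k V_k f)$ for $f=1$, $f=\log r_N$, and $f=Z$. The first two choices and \eref{average} give
\begin{equation*}
\E_\theta Z = 0 \quad \text{and} \quad \E_\theta (Z\log r_N) = 2\sum_k \E_\theta \chi_k \geq N.
\end{equation*}
For the third choice, apply \lref{parts} once more to the terms $\sigma_k\chi_l V_l\chi_k$. Since the flows commute, we obtain
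\begin{equation*}
\E_\theta Z^2 = \sum_{|k-l|\leq1} \E_\theta \big( \chi_k\chi_l V_l\sigma_k + (V_k\chi_l)(V_l\chi_k) \big).
\end{equation*}
For $4 \leq k \leq N-3$, the quantity $M^{-1}\sum_l \chi_k\chi_l V_l\sigma_k$ is a bounded Lipschitz function of $\zeta_{k-2},\dots,\zeta_{k+1}$. By \eref{derivatives}, its value when these all equal $\zeta_*$ is $(4\kappa+4b_*^2)-2b_*^2-2b_*^2 = 4\kappa$. Using \eref{average},
\begin{equation*}
\E_\theta Z^2 \leq C(|\kappa|+\eta^{1/2})MN + CM + CN \leq C\eta^{1/2}MN.
\end{equation*}
The Cauchy--Schwarz inequality gives $\Var_\theta(\log r_N) \geq N^2/\E_\theta Z^2$.
\end{proof}

\begin{proof}[Proof of \tref{all}]
Let $s'=1-\ep/2$, and let $\Lambda$ be as in the proof of \tref{main}. We have $\Lambda(0)=0$, and $\Lambda(s') \leq C_\ep\log M$ by \eref{apriori}. If $|\kappa| \leq c\eta^3$, $N \geq \eta^{-4}$, and $M \geq C_{\ep,\eta}$, then \lref{variance} gives $\Lambda'' \geq cN/(\eta^{1/2}M)$ on $(0,s')$. Therefore
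\begin{equation*}
\Lambda(s) \leq C_\ep\log M - \frac{c\ep^2 N}{\eta^{1/2}M}.
\end{equation*}
Choose $\eta$, depending only on $\ep$, so that $c\ep^2\eta^{-1/2} \geq \ep^{-1}$. For $N<\eta^{-4}$ the same bound holds by \eref{apriori}. In view of \eref{reduce} and \eref{vector}, this proves the theorem when $|\kappa| \leq \kappa_0$, for some $\kappa_0>0$ depending only on $\ep$.

If $\kappa \geq \kappa_0$, apply \tref{main} with $\min\{\ep,\kappa_0\}$ in place of $\ep$.

If $\kappa \leq -\kappa_0$, then $|\lambda| \geq 2\sqrt3+c_\ep$. Consider $n=\lceil M^{1/2} \rceil$ blocks. By \eref{norm} and the Neumann series, $\|G_{1,n}\| \leq C_\ep e^{-c_\ep n}$ outside an event of probability at most $e^{-c_\ep M}$. On that event, use H\"older's inequality and \eref{apriori} with $p=s'$. This gives $m_n(s) \leq e^{-c_\ep n}$ for large $M$. Iterating \eref{submult}, and using \eref{apriori} for the leftover blocks, we obtain $m_N(s) \leq M^{C_\ep} e^{-N/(n+1)}$ for every $N$. Since $n+1 \leq \ep M$, the theorem follows from \eref{reduce}.
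\end{proof}

\end{document}
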